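\documentclass[11pt, reqno]{amsart}
\usepackage{amsfonts, amssymb}
\usepackage{hyperref}
\usepackage{parskip}
\usepackage{fullpage}

\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\renewcommand{\Re}{\mathrm{Re}\,}
\renewcommand{\Im}{\mathrm{Im}\,}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\DeclareMathOperator{\Tr}{Tr}

\title{A controlling norm for the mean-field dynamics of anyons}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We derive the Chern--Simons--Schr\"odinger equation from the dynamics of $N$ anyons with statistics parameter $\beta/N$. For ideal, point-like anyons the derivation holds for every $\beta$, for all times, and for all condensed data of bounded energy per particle. For anyons of subexponentially small radius and arbitrary spin coupling, it holds while a many-body space-time $L^4$ norm stays bounded, which is always the case in the defocusing range.
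\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

We study the dynamics of $N$ anyons in the plane, represented as bosons that each carry a small magnetic flux. Fix $\beta > 0$ and $s \in \R$, and set $\alpha := \beta/N$. Let $\chi \geq 0$ be a bounded radial function of integral one supported in the unit disc, and put
\[
w(x) = w_0(x) := \log |x|, \qquad \chi_R := R^{-2} \chi(\cdot/R), \qquad w_R := w * \chi_R
\]
With $\nabla^\perp := (-\partial_2, \partial_1)$ and $x_{jl} := x_j - x_l$, the covariant derivative of the $j$-th particle is
\[
D_j := \nabla_j + i \alpha \sum_{l \neq j} \nabla^\perp w_R(x_{jl})
\]
and the evolution is
\begin{equation} \label{NB}
i \partial_t \Psi_N = H_{N,R} \Psi_N,
\qquad
H_{N,R} := - \sum_{j} D_j^2 + 2 \pi s \alpha \sum_{j} \sum_{l \neq j} \chi_R(x_{jl})
\end{equation}
For $R > 0$ these are \emph{extended} anyons of radius $R$ and spin coupling $s$, and the form domain is $H^1(\R^{2N})$. For $R = 0$ they are \emph{ideal} anyons. In that case the last term is absent, and $H_{N,0}$ is the Friedrichs extension from $C_c^\infty(\Omega)$, where $\Omega \subset \R^{2N}$ is the set on which all $x_{jl} \neq 0$. We always take $\Psi_N$ to be symmetric and normalized in $L^2$, and we write $\gamma_N^{(k)}$ for its $k$-particle density matrix, of trace one.

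The equation expected as $N \to \infty$ and $R \to 0$ is the Chern--Simons--Schr\"odinger equation in the Coulomb gauge,
\begin{equation} \label{CSS}
i \partial_t u = h_u u, \qquad u(0) = u_0
\end{equation}
where
\[
\begin{split}
h_\vp &:= -(\nabla + i A_\vp)^2 - 2 \beta \, \nabla^\perp w * J_\vp + 2 \kappa |\vp|^2 \\
A_\vp &:= \beta \, \nabla^\perp w * |\vp|^2, \qquad J_\vp := \Im \big( \bar{\vp} (\nabla + i A_\vp) \vp \big)
\end{split}
\]
and the convolution with $J_\vp$ includes a dot product. It is the Hamiltonian flow of
\begin{equation} \label{energy}
E(\vp) := \int_{\R^2} |(\nabla + i A_\vp) \vp|^2 + \kappa |\vp|^4 \, dx
\end{equation}
The scaling $u(t,x) \mapsto \lambda u(\lambda^2 t, \lambda x)$ preserves the equation, the mass, and the $L^4_{t,x}$ norm.

Anyons were introduced in \cite{LeMy77, Wi82}, and \eqref{CSS} was proposed as their classical field theory in \cite{JaPi90}. For its Cauchy theory see \cite{BeBoSa95, Hu13, LiSmTa14, Lim18}. We use the following result of Lim \cite{Lim18}, whose normalization differs from ours by a constant factor and a reflection. Uniqueness in this class is due to Huh \cite{Hu13}.

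\begin{thm}[Local existence] \label{thm:local}
Let $\kappa \in \R$ and $u_0 \in H^1(\R^2)$. There is a time $T > 0$, depending only on $\beta$, $\kappa$ and a bound for $\|u_0\|_{H^1}$, such that \eqref{CSS} has a unique solution in $C([0,T]; H^1)$. Its $L^2$ norm is conserved.
\end{thm}

Most work on the limit $N \to \infty$ concerns ground states of extended anyons. For $s = 0$, Lundholm and Rougerie \cite{LuRo15} derived \eqref{energy} with $\kappa = 0$ when $R$ is a small negative power of $N$. The range of radii was enlarged in \cite{Gi20, Vi25}. Ataei, Lundholm and Girardot \cite{AtLuGi25} computed the energy of correlated trial states and thereby identified the expected coupling, which is $\kappa = 2\pi\beta$ for ideal anyons. The closest earlier work is that of Girardot and Lee \cite{GiLe24}. They derived \eqref{CSS} from \eqref{NB} for $s = 0$ and product data, on a finite time interval and with a rate, for radii of order $(\log N)^{-1/2+}$. Such discs are far larger than the distance between particles. We know of no earlier derivation of the dynamics for algebraically small radii or for ideal anyons.

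The form of our continuation criterion comes from the work of Dodson and Smith \cite{DoSm15} on energy-critical Schr\"odinger maps, whose gauge field system is a covariant Schr\"odinger equation closely related to \eqref{CSS}. They single out one scale-invariant space-time $L^4$ norm and show that a solution continues while this norm is finite, however large it is. The magnetic term is not perturbative, and there a Gronwall argument takes the place of smallness. Our criterion concerns the persistence of condensation instead of regularity. The many-body counterpart of their norm is
\[
S_N(T) := \left( \int_0^T \la \Psi_N(t), \chi_R(x_{12}) \Psi_N(t) \ra \, dt \right)^{\frac14}
\]
which for a condensate $\vp(t)^{\otimes N}$ tends to $\|\vp\|_{L^4([0,T] \times \R^2)}$ as $R \to 0$. We show that nothing else has to be controlled, and then we control it when $s > -1$. Our estimates differ from those of \cite{DoSm15}, since we have no dispersive bounds for the limit points of \eqref{NB}.

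\begin{thm}[Main result] \label{thm:main}
Let $\beta > 0$, and let $u_0 \in H^1(\R^2)$ with $\|u_0\|_{L^2} = 1$. Suppose that the data $\Psi_N(0)$ lie in the form domain and satisfy
\begin{equation} \label{data}
\sup_N \| D_1 \Psi_N(0) \|_{L^2} < \infty,
\qquad
\lim_{N \to \infty} \Tr \big| \gamma_N^{(1)}(0) - |u_0\ra\la u_0| \big| = 0
\end{equation}

\emph{(a) Ideal anyons.} Let $R = 0$ and $\kappa = 2\pi\beta$. Then the solution $u$ of \eqref{CSS} is global, and for every $T > 0$ and $k \geq 1$
\begin{equation} \label{conv}
\lim_{N \to \infty} \, \sup_{0 \leq t \leq T} \Tr \big| \gamma_N^{(k)}(t) - |u(t)^{\otimes k}\ra\la u(t)^{\otimes k}| \big| = 0
\end{equation}
The same holds for $\Psi_N(0) = u_0^{\otimes N}$, although this state is in general not in the form domain.

\emph{(b) Extended anyons.} Let $0 < R = R_N \to 0$ and $\kappa = 2\pi\beta s$, and assume that either $s = 1$ or $\log(1/R_N) = o(N)$. If $\sup_N S_N(T) < \infty$, then $u$ exists on $[0,T]$ and \eqref{conv} holds for every $k$. If $s > -1$, then $\sup_N S_N(T) < \infty$ for every $T$.
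\end{thm}

A reflection of the plane reverses the sign of the flux, so ideal anyons of either sign have the repulsive coupling $2\pi|\beta|$, although their Hamiltonian contains no potential. Product data satisfy \eqref{data} when $\log(1/R_N) = o(N)$; see \eqref{product}. The range $s > -1$ is the defocusing range of \cite{LiSm16}. Outside it solutions of \eqref{CSS} can blow up \cite{JaPi90, BeBoSa95}, and our result is conditional. We do not obtain a rate of convergence, and we do not treat exponentially small positive radii when $s \neq 1$. Theorem \ref{thm:main} follows from a technical result stated in \S \ref{sec:main}.

Several other ideas are borrowed. The factorization in \S \ref{sec:gauge} is the self-dual one of \cite{JaPi90}, and the removal of the singular interaction by a Jastrow factor goes back to perturbative studies of anyons \cite{McOu91, Se91}. Dressing an observable with pair correlations is a device of Pickl \cite{Pi15}, used in two dimensions in \cite{JeLePi19}. The description of limit points by a Liouville equation is due to Ammari and Nier \cite{AmNi15}. In \S \ref{sec:closer} we combine Yudovich's method \cite{Yu63} with a concave test function, as in \cite{CrDe08}.

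\section{The complex gauge} \label{sec:gauge}

Inner products are antilinear in the first argument, and $\| \cdot \|$ denotes the $L^2$ norm or the operator norm on $L^2$. Implicit constants may depend on $\beta$, $s$, $\chi$ and on the test function in use, but not on $N$, $R$ or $\eps$ unless indicated.

Newton's theorem gives $w_R(x) = \int \log \max(|x|, R|y|) \chi(y) \, dy$. Hence $w_R$ is nondecreasing in $R$ and equals $w$ for $|x| \geq R$. For $R > 0$ its gradient is Lipschitz, $|\nabla w_R| \leq |x|^{-1}$, $|\nabla w_R| \lesssim R^{-1}$, and $\Delta w_R = 2\pi \chi_R$. For $R < \eps < 1$ set
\[
\omega := w_R - w_\eps
\]
Then $-\log^+(\eps/|x|) \leq \omega \leq 0$, and for $\sigma \geq 0$
\begin{equation} \label{kernels}
|\omega| \lesssim \eps^{\frac34} |x|^{-\frac34}, \qquad
|\nabla w_\eps| \lesssim \eps^{-\frac14} |x|^{-\frac34}, \qquad
|\nabla \omega| \leq \eps^{\sigma} |x|^{-1-\sigma}, \qquad
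\|\nabla \omega\|^2 \lesssim \log \frac{e}{R}
\end{equation}

Write $\partial^\pm := \partial_{x^1} \pm i \partial_{x^2}$ and
\[
Q_j^\pm := D_j^1 \pm i D_j^2 = \partial_j^\pm \mp \alpha \sum_{l \neq j} \partial^\pm w_R(x_{jl})
\]
so that $(Q_j^\pm)^* = -Q_j^\mp$. For $R > 0$, computing $[D_j^1, D_j^2]$ yields
\begin{equation} \label{Bog}
\| Q_j^\pm \Psi \|^2 = \| D_j \Psi \|^2 \pm 2\pi\alpha \sum_{l \neq j} \la \Psi, \chi_R(x_{jl}) \Psi \ra
\end{equation}
In particular the last sum, with its factor $2\pi\alpha$, is at most $\|D_j \Psi\|^2$, and $\|Q_j^\pm \Psi\|^2 \leq 2\|D_j \Psi\|^2$. The form of $H_{N,R}$ on $H^1(\R^{2N})$ is
\[
q = c_+ q^+ + c_- q^-, \qquad c_\pm := \frac{1 \pm s}{2}, \qquad q^\pm(\Psi, \Phi) := \sum_j \la Q_j^\pm \Psi, Q_j^\pm \Phi \ra
\]
For $R = 0$ we have instead $\|Q_j^\pm \Psi\| = \|D_j \Psi\|$ on $C_c^\infty(\Omega)$, and hence on the form domain.

The operators $Q_j^+$ allow gauge transformations with a real exponent. Let $\cP$ be a set of pairs $e = \{i,j\}$, write $x_e = \pm x_{ij}$, and put $\Gamma := \alpha \sum_{e \in \cP} \omega(x_e) \leq 0$. Then
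\begin{equation} \label{gauge}
Q_j^+ e^{\Gamma} = e^{\Gamma} \tilde{Q}_j^+, \qquad \tilde{Q}_j^+ := Q_j^+ + \partial_j^+ \Gamma
\end{equation}
and $\tilde{Q}_j^+$ is obtained from $Q_j^+$ by replacing $w_R$ with $w_\eps$ for the pairs in $\cP$. So the Jastrow factor $e^\Gamma \leq 1$ enlarges the radius of these pairs from $R$ to $\eps$, with no error term.

From now on $\kappa = 2\pi\beta s$, with $s = 1$ for ideal anyons. With $Q_\vp^\pm := \partial^\pm \mp \beta\, \partial^\pm w * |\vp|^2$, the computation behind \eqref{Bog} gives $E(\vp) = \sum_\pm c_\pm \|Q_\vp^\pm \vp\|^2$. The derivative of \eqref{energy} in the direction $f \in H^1$ is $2 \Re \la h_\vp \vp, f \ra$. Differentiating the factorized expression and using complex linearity in $f$, we find
\begin{equation} \label{hfactor}
\begin{split}
\la h_\vp \vp, f \ra &= \sum_\pm c_\pm \Big( \la Q_\vp^\pm \vp, Q_\vp^\pm f \ra + \la \vp, (2\, \Re G^\pm) f \ra \Big) \\
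G^\pm(x) &:= \mp \beta \int \partial^\pm w(y - x) \, \overline{Q_\vp^\pm \vp}(y) \, \vp(y) \, dy
\end{split}
\end{equation}

The next lemma lets us work with $R > 0$ throughout. Its first assertion is in \cite{LuSo14}.

\begin{lem} \label{lem:ideal}
The form domain of $H_{N,0}$ consists of all $\Psi \in L^2$ whose distributional derivatives $D_j \Psi$ on $\Omega$ are in $L^2$. If $s = 1$ and $N$ is fixed, then $e^{-itH_{N,R}} \to e^{-itH_{N,0}}$ strongly as $R \to 0$, uniformly for bounded $t$.
\end{lem}
\begin{proof}
Such a $\Psi$ is the limit of $\Psi \min(1, n/|\Psi|)$ in the form norm, so we may assume that it is bounded. After a cutoff we may also assume that its support is bounded. The complement of $\Omega$ has codimension two. Multiplying by logarithmic cutoffs, whose gradients tend to zero in $L^2_{\mathrm{loc}}$, we therefore reduce to compact support in $\Omega$, where we mollify.

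For nonreal $z$ and $g \in L^2$, the functions $\Phi_R = (H_{N,R} - z)^{-1} g$ and $D_j \Phi_R$ are bounded in $L^2$, because $s \geq 0$. On a compact subset of $\Omega$, the coefficients of $D_j$ and $H_{N,R}$ agree with those for $R = 0$ once $R$ is small. So any weak limit $\Phi$ of $\Phi_R$ lies in the form domain of $H_{N,0}$ and solves $(H_{N,0} - z)\Phi = g$ against the form core $C_c^\infty(\Omega)$. Thus the resolvents converge weakly for all nonreal $z$. This implies that they converge strongly, and hence so do the unitary groups.
\end{proof}

\section{Function spaces}

We use the fractional Hardy inequality on $\R^2$ \cite{He77},
\begin{equation} \label{Hardy}
\big\| |x - y|^{-\sigma} g \big\|_{L^2_x} \lesssim \big\| |\nabla|^\sigma g \big\|, \qquad 0 \leq \sigma < 1
\end{equation}
Let $B$ be the closed unit ball of $L^2(\R^2)$. For $\vp \in B$ set $M = M(\vp) := 1 + \|\nabla \vp\| \in [1, \infty]$. The case $\sigma = \frac12$ of \eqref{Hardy} and the Gagliardo--Nirenberg inequality give
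\begin{equation} \label{meanfield}
\big\| |x|^{-1} * |\vp|^2 \big\|_{L^\infty} + \|\vp\|_{L^4}^2 + \|J_\vp\|_{L^1} \lesssim M,
\qquad
|\la f, h_\vp \vp \ra| \lesssim \|f\|_{H^1} M^2
\end{equation}

For $R > 0$ and a normalized symmetric $\Psi \in H^1(\R^{2N})$, set
\[
\Lambda := 1 + \|D_1 \Psi\|
\]
This quantity does not obviously control $\nabla_1 \Psi$ uniformly in $R$, but the following weaker bounds are enough.

\begin{lem} \label{lem:Psi}
For distinct $i, j, l$ and $0 \leq \sigma \leq \frac34$,
\[
\big\| |x_{ij}|^{-\sigma} \Psi \big\| + \big\| |x_{ij}|^{-\frac12} |x_{il}|^{-\frac12} \Psi \big\| + \big\| \la \nabla_i \ra^{\frac34} \Psi \big\| \lesssim \Lambda
\]
\end{lem}
\begin{proof}
The diamagnetic inequality gives $\|\nabla_j |\Psi|\| \leq \Lambda$, so \eqref{Hardy} bounds the first term. Applying \eqref{Hardy} in $x_j$ and then in $x_l$ bounds the second by a multiple of $\| |\nabla_j|^{1/2} |\nabla_l|^{1/2} |\Psi| \| \leq \Lambda$. By the dual of \eqref{Hardy} with $\sigma = \frac14$,
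\[
\big\| \la \nabla_i \ra^{-\frac14} \nabla_i \Psi \big\| \lesssim \|D_i \Psi\| + \alpha \sum_{l \neq i} \big\| |x_{il}|^{-\frac34} \Psi \big\| \lesssim \Lambda
\]
which bounds the third.
\end{proof}

Next we introduce the observables. Fix $k \geq 1$ and $f \in C_c^\infty(\R^2)$. Call the particles $1, \dots, k$ \emph{marked}, and let $\cP$ be the set of pairs that contain a marked particle. There are at most $kN$ such pairs. With $X = (x_1, \dots, x_k)$ and $U = f^{\otimes k}$, define
\[
L \Phi := \int \overline{U(X)} \, \Phi \, dX, \qquad L^* \psi = U \psi, \qquad O := L^* L
\]
Thus $\la \Psi, O \Psi \ra = \la U, \gamma^{(k)} U \ra$.

\begin{lem} \label{lem:marked}
Let $e \neq e'$ be pairs in $\cP$, and let $Z$ be a function with $|Z| \leq 1$. Then
\begin{align}
\big\| |x_e|^{-\frac34} L^* \big\| &\lesssim 1 \label{W1} \\
\big\| |x_e|^{-\frac34} |x_{e'}|^{-\frac34} O Z \Psi \big\| &\lesssim \Lambda \label{W2} \\
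\big\| L Z \, \nabla \omega(x_e) \Psi \big\| &\lesssim \eps^{\frac12} \Lambda \label{W3}
\end{align}
The bound \eqref{W1} remains true if $U$ is replaced by one of its derivatives.
\end{lem}
\begin{proof}
For \eqref{W1}, integrate first in a marked variable of $e$ and use that $|x|^{-3/2}$ is locally integrable. If $e$ and $e'$ share no marked particle, we do this once for each pair and obtain \eqref{W2}. Otherwise $e = \{i,j\}$ and $e' = \{i,l\}$ with $i$ marked, and we use
\[
\int |x_{ij}|^{-\frac32} |x_{il}|^{-\frac32} \, dx_i = C |x_{jl}|^{-1}
\]
If $j$ or $l$ is marked, we then integrate in that variable. If neither is, $|x_{jl}|^{-1/2}$ commutes with $LZ$ and Lemma \ref{lem:Psi} applies. For \eqref{W3}, write $|\nabla \omega| \leq \eps^{1/2} |x|^{-3/4} |x|^{-3/4}$, and use the adjoint of \eqref{W1} for one factor and Lemma \ref{lem:Psi} for the other.
\end{proof}

Limit points are described by the weak quantum de Finetti theorem \cite{AmNi08}, \cite[Theorem 2.2]{LeNaRo14}.

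\begin{thm} \label{thm:dF}
Suppose that, along a sequence of normalized symmetric states with $N \to \infty$, $\gamma_N^{(k)}$ converges weak-$*$ in the trace class to $\gamma^{(k)}$ for every $k$. Then there is a unique Borel probability measure $\mu$ on $B$, invariant under $\vp \mapsto e^{i\vartheta} \vp$, such that $\gamma^{(k)} = \int |\vp^{\otimes k}\ra\la\vp^{\otimes k}| \, d\mu(\vp)$ for every $k$.
\end{thm}

\section{The main result} \label{sec:main}

Here we state our main technical result, reduce it to two propositions, and deduce Theorem \ref{thm:main}. We write $\Lambda_N(t) = 1 + \|D_1 \Psi_N(t)\|$.

\begin{thm}[Main technical result] \label{thm:tech}
Let $0 < R_N \to 0$, and assume that $s = 1$ or $\log(1/R_N) = o(N)$. Let $\Psi_N$ solve \eqref{NB} with data in $H^1(\R^{2N})$ such that $\gamma_N^{(1)}(0) \to |u_0\ra\la u_0|$ in trace norm, where $u_0 \in H^1$. If
\begin{equation} \label{control}
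\sup_N \int_0^T \Lambda_N(t)^2 \, dt < \infty
\end{equation}
then the solution $u$ of \eqref{CSS} exists on $[0,T]$ and \eqref{conv} holds.
\end{thm}
\begin{proof}
Let $T^*$ be the maximal time of existence of $u$. If $T^* < \infty$, then Theorem \ref{thm:local} and scaling give $(T^* - t) M(u(t))^2 \gtrsim 1$, so that $\int_0^{T^*} M(u)^2 \, dt = \infty$.

By Proposition \ref{prop:limit}, every subsequence has a further subsequence along which the density matrices converge to the moments of measures $\mu_t$ with $\int_0^T \int M^2 \, d\mu_t \, dt < \infty$. By Proposition \ref{prop:rigid}, $\mu_t$ is carried by the circle $\{e^{i\vartheta} u(t)\}$ whenever $t \leq T$ and $t < T^*$. Hence $M(u)^2$ is integrable on $[0, \min(T, T^*))$, and so $T^* > T$.

The convergence in Proposition \ref{prop:limit} is uniform in $t$, and $u([0,T])$ is compact in $L^2$. Therefore $\la u(t), \gamma_N^{(1)}(t) u(t) \ra \to 1$ uniformly on $[0,T]$. Since the limit does not depend on the subsequence, this holds for the full sequence. Finally, the trace norm in \eqref{conv} is at most $2 k^{1/2} (1 - \la u, \gamma_N^{(1)} u \ra)^{1/2}$.
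\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We begin with (b). By symmetry and \eqref{Bog}, the conserved energy per particle is
\[
N^{-1} q(\Psi_N, \Psi_N) = \|D_1 \Psi_N\|^2 + s \, m_N,
\qquad
0 \leq m_N := 2\pi\alpha(N-1) \la \Psi_N, \chi_R(x_{12}) \Psi_N \ra \leq \|D_1 \Psi_N\|^2
\]
It is bounded, by \eqref{data}. Hence $\int_0^T \Lambda_N^2 \, dt \lesssim T + S_N(T)^4$, and Theorem \ref{thm:tech} applies. If $s > -1$, the energy per particle is at least $\min(1, 1+s) \|D_1 \Psi_N\|^2$. Then $m_N$ is bounded and $S_N(T)^4 \lesssim T$.

For (a), fix $T$. Approximate $\Psi_N(0)$ to within $1/N$ in the form norm by a normalized symmetric $\Phi_N \in C_c^\infty(\Omega)$. Take $s = 1$. Choose $R_N \leq 1/N$ so small that all $|x_{jl}| > R_N$ on the support of $\Phi_N$ and, by Lemma \ref{lem:ideal},
\[
\sup_{0 \leq t \leq T} \big\| e^{-itH_{N,R_N}} \Phi_N - e^{-itH_{N,0}} \Phi_N \big\| \leq 1/N
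\]
Part (b) applies to $\Phi_N$. Its evolution stays within $2/N$ of $\Psi_N(t)$ in $L^2$, which gives \eqref{conv}.

It remains to treat $\Theta = u_0^{\otimes N}$. Let $\rho = |u_0|^2 \in L^1 \cap L^2$, and let $D_1^{(\ell)}$ denote $D_1$ with radius $0 < \ell < 1$. Separating the diagonal terms in the square of the magnetic potential, we get
\begin{equation} \label{product}
\|D_1^{(\ell)} \Theta\|^2 \lesssim \|\nabla u_0\|^2 + \big\| |x|^{-1} * \rho \big\|_{L^\infty}^2 + \frac1N \int (|\nabla w_\ell|^2 * \rho) \, \rho \, dx \lesssim 1 + \frac{\log(e/\ell)}{N}
\end{equation}
Take $\ell = N^{-2}$ and $Z = \exp\big( \alpha \sum_{j < l} (w - w_\ell)(x_{jl}) \big) \leq 1$. Since $Z = 1$ unless some $|x_{jl}| < \ell$, we have $\|(1 - Z)\Theta\|^2 \lesssim N^2 \ell^2 \|\rho\|^2 \to 0$. Since $Z \lesssim_N |x_{jl}|^\alpha$ for every pair, \eqref{Hardy} and Lemma \ref{lem:ideal} show that $Z\Theta$ is in the form domain of $H_{N,0}$. By \eqref{gauge}, applied with $R = 0$ to all pairs,
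\[
\|D_1 (Z\Theta)\| = \|Q_1^+ (Z\Theta)\| \leq \sqrt2 \, \|D_1^{(\ell)} \Theta\| \lesssim 1
\]
So $Z\Theta/\|Z\Theta\|$ satisfies \eqref{data}, and by unitarity its evolution stays close to that of $\Theta$.
\end{proof}

\section{Bounds along the many-body flow} \label{sec:flow}

In this section we show that the limit points of \eqref{NB} are statistical solutions of \eqref{CSS}. The hypotheses of Theorem \ref{thm:tech} are in force.

\begin{prop} \label{prop:limit}
Every subsequence has a further subsequence for which there are probability measures $\mu_t$ on $B$, $0 \leq t \leq T$, with the following properties. For every $k$ and every compact operator $\cK$ on $L^2(\R^{2k})$,
\begin{equation} \label{moments}
\Tr \cK \gamma_N^{(k)}(t) \to \int \la \vp^{\otimes k}, \cK \vp^{\otimes k} \ra \, d\mu_t
\end{equation}
uniformly in $t$. Moreover
\begin{equation} \label{H1}
\int_0^T \int M(\vp)^2 \, d\mu_t \, dt < \infty
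\end{equation}
and for $f \in H^1$, $k \geq 1$ and $0 \leq t_1 \leq t_2 \leq T$, with $z := \la f, \vp \ra$,
\begin{equation} \label{Liouville}
\int |z|^{2k} \, d\mu_{t_2} - \int |z|^{2k} \, d\mu_{t_1}
= \int_{t_1}^{t_2} \int 2k |z|^{2k-2} \, \Im \big( \bar{z} \la f, h_\vp \vp \ra \big) \, d\mu_t \, dt
\end{equation}
\end{prop}

The proof comes after two lemmas. Fix $k$, $f \in C_c^\infty$ and $0 < \eps < 1$, and take $N$ so large that $R < \eps$. We drop the index $N$ from $\Psi$ and $\Lambda$. By $o(1)$ we mean a quantity that tends to zero as $N \to \infty$, uniformly in $t$, when $k$, $f$ and $\eps$ are fixed. Let $\cP$, $L$, $O$ be as in Lemma \ref{lem:marked}, and let $\Gamma$ be as in \eqref{gauge}.

When $s = 1$ we remove the scales between $R$ and $\eps$ by the Jastrow factor. Otherwise we use the first lemma, in which permutation symmetry shows that these scales contribute little.

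\begin{lem} \label{lem:E}
If $\log(1/R) = o(N)$, then for either sign
\[
\cE^\pm := \sum_j \la Q_j^\pm \Psi, (\partial_j^\pm \Gamma) O \Psi \ra
\quad \text{satisfies} \quad
|\cE^\pm| \lesssim \big( \eps^{\frac14} + o(1) \big) \Lambda^2
\]
\end{lem}
\begin{proof}
We treat the plus sign; the other case is the same with $(\partial^\pm, \alpha)$ replaced by $(\partial^\mp, -\alpha)$. Let $\psi = L\Psi$, $\Theta = U\psi$, and $g_{ij} = \partial^+ \omega(x_{ij}) = -g_{ji}$. For unmarked $j$ we write $Q_j^+ = (Q_i^+ + Q_j^+) - Q_i^+$, where $i$ is the marked member of the pair. This gives
\[
\cE^+ = \sum_{i \leq k} \la Q_i^+ \Psi, g_i \Theta \ra + \alpha \sum_{i \leq k < j} \la (Q_i^+ + Q_j^+) \Psi, g_{ji} \Theta \ra,
\qquad
g_i := \alpha \sum_{l \neq i} g_{il} + \alpha \sum_{l > k} g_{il}
\]

\textbf{The first sum.}
We expand $|g_i|^2$ and use \eqref{kernels} on the diagonal and \eqref{W2} off it:
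\[
\|g_i \Theta\|^2 \lesssim \alpha^2 \sum_l \|g_{il} \Theta\|^2 + \alpha^2 \eps \sum_{l \neq l'} \big\| |x_{il}|^{-\frac34} |x_{il'}|^{-\frac34} \Theta \big\|^2
\lesssim \frac{\log(e/R)}{N} + \eps \Lambda^2
\]

\textbf{The second sum.}
It is enough to bound each inner product. The operator $Q_i^- + Q_j^-$ commutes with $g_{ji}$, so this inner product equals $-\la \Psi, g_{ji} (Q_i^- + Q_j^-) \Theta \ra$. The contributions of the pair $\{i,j\}$ to $Q_i^-$ and $Q_j^-$ cancel, because $\partial^- w_R$ is odd. Hence
\[
(Q_i^- + Q_j^-) \Theta = (\partial_i^- U) \psi + U \psi_j + \alpha \sum_e \partial^- w_R(x_e) \Theta
\]
Here $e \in \cP$ runs over the pairs that have exactly one particle in common with $\{i,j\}$, each suitably oriented, and
\[
\psi_j := L Q_j^- \Psi - \alpha \sum_{i' \leq k} L \, \partial^- w_R(x_{ji'}) \Psi
\]
By \eqref{W1} and Lemma \ref{lem:Psi}, $\|\psi_j\| \lesssim \Lambda$. Since $|g_{ji}| \leq \eps^{1/2} |x_{ij}|^{-3/4} |x_{ij}|^{-3/4}$, the same two estimates show that the first two terms contribute at most $C\eps^{1/2} \Lambda^2$. For the last term we use
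\[
|g_{ji}| \, |\partial^- w_R(x_e)| \leq \eps^{\frac14} \Big( |x_{ij}|^{-\frac12} \big(1 + |x_e|^{-\frac12}\big) \Big) \Big( |x_{ij}|^{-\frac34} |x_e|^{-\frac34} \Big)
\]
We place the first bracket on $\Psi$ by Lemma \ref{lem:Psi} and the second on $\Theta$ by \eqref{W2}. There are $O(N)$ pairs $e$, so the contribution is at most $C \eps^{1/4} \Lambda^2$.
\end{proof}

Set $\theta = 1$ if $s = 1$ and $\theta = 0$ otherwise. Let $Z := e^{\theta \Gamma}$, $K^\pm_{jl} := \partial^\pm w_\eps(x_{jl})$, and
\[
\cM^\pm := \big\la Q_1^\pm \Psi, (\partial_1^\pm \mp \beta K^\pm_{1,k+1}) O \Psi \big\ra \mp \beta \big\la Q_{k+1}^\pm \Psi, [K^\pm_{k+1,1}, O] \Psi \big\ra
\]
Note that $|\cM^\pm| \lesssim_\eps \Lambda$.

\begin{lem} \label{lem:comm}
We have $\|ZOZ - O\| \lesssim \eps^{3/4}$ and
\[
\Big| \Im q(\Psi, ZOZ\Psi) - k \sum_\pm c_\pm \Im \cM^\pm \Big| \lesssim \big( \eps^{\frac14} + o(1) \big) \Lambda^2
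\]
\end{lem}
\begin{proof}
The form $q^-$ is present only when $Z = 1$, and then it is treated like $q^+$, with $(\partial^+, \alpha)$ replaced by $(\partial^-, -\alpha)$. So we consider $q^+$ and drop the superscript. Let $\Theta = OZ\Psi$.

Since $|Z - 1| \leq \alpha \sum_{e \in \cP} |\omega(x_e)|$, \eqref{kernels} and Lemmas \ref{lem:Psi} and \ref{lem:marked} give, for $e \in \cP$,
\begin{equation} \label{removeZ}
\begin{gathered}
\|(Z-1)L^*\| \lesssim \eps^{\frac34}, \qquad \|K_e L^*\| \lesssim \eps^{-\frac14}, \qquad \|K_e \Psi\| \lesssim \eps^{-\frac14} \Lambda \\
\|(Z-1) K_e \Theta\| \lesssim \eps^{\frac12} \Lambda + o(1)
\end{gathered}
\end{equation}
In the last bound, the pairs $e' \neq e$ in $Z - 1$ are handled by \eqref{W2}, and the pair $e$ itself carries the factor $\alpha \to 0$. The first bound gives the first assertion, and it also holds with $U$ replaced by a derivative.

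By \eqref{gauge},
\[
Q_j Z = Z \big( \tilde{Q}_j - (1-\theta) \partial_j \Gamma \big), \qquad
\tilde{Q}_j Z = Z \big( Q_j + (1+\theta) \partial_j \Gamma \big)
\]
For $i \leq k$ we have $\tilde{Q}_i = \partial_i - \alpha \sum_{l \neq i} K_{il}$. For $j > k$ we have $[\tilde{Q}_j, O] = -\alpha \sum_{i \leq k} [K_{ji}, O]$. Therefore
\[
q^+(\Psi, Z\Theta) = \sum_{j > k} \|L Z Q_j \Psi\|^2 + \mathrm{I} + \mathrm{II} + \mathrm{III} - (1-\theta) \cE^+
\]
where
\[
\begin{split}
\mathrm{I} &:= \sum_{i \leq k} \la Q_i \Psi, Z \tilde{Q}_i O Z \Psi \ra \\
\mathrm{II} &:= -\alpha \sum_{i \leq k < j} \la Q_j \Psi, Z [K_{ji}, O] Z \Psi \ra \\
\mathrm{III} &:= (1+\theta) \sum_{j > k} \la Q_j \Psi, Z O Z (\partial_j \Gamma) \Psi \ra
\end{split}
\]
The first sum is real. The last term vanishes if $s = 1$, and otherwise it is bounded by Lemma \ref{lem:E}. By \eqref{W3}, $|\mathrm{III}| \lesssim \eps^{1/2} \Lambda^2$. In I and II we use
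\[
\begin{split}
Z \tilde{Q}_i O Z - \tilde{Q}_i O &= (Z-1) \tilde{Q}_i O Z + \tilde{Q}_i O (Z-1) \\
Z [K, O] Z - [K, O] &= (Z-1) K O Z + K O (Z-1) - (Z-1) O K Z - O (Z-1) K
\end{split}
\]
By \eqref{removeZ} and its adjoints, each term on the right maps $\Psi$ to a function of norm at most $C\eps^{1/2} \Lambda + o(1)$. So we may replace $Z$ by $1$ in I and II. By the symmetry of $\Psi$ and $U$, what remains differs from $k \cM^+$ by $O_\eps(\Lambda/N)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:limit}]
We first extract the measures, then prove \eqref{H1}, and finally pass to the limit in $\cM^\pm$.

\textbf{Compactness.}
The self-adjoint operator $ZOZ$ is bounded on $H^1(\R^{2N})$, so the time derivative of $\la \Psi, ZOZ\Psi \ra$ is $-2\, \Im q(\Psi, ZOZ\Psi)$. Lemma \ref{lem:comm} and \eqref{control} give
\begin{equation} \label{approx}
\bigg| \Big[ \la U, \gamma_N^{(k)}(t) U \ra \Big]_{t_1}^{t_2} + 2k \sum_\pm c_\pm \int_{t_1}^{t_2} \Im \cM^\pm \, dt \bigg| \lesssim \eps^{\frac14} + o(1)
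\end{equation}
The integral is $O_\eps(|t_2 - t_1|^{1/2})$. Hence the functions $t \mapsto \la U, \gamma_N^{(k)}(t) U \ra$ are asymptotically equicontinuous. Along a subsequence they converge uniformly, for all $k$ and for $f$ in a countable dense set. By polarization, the operators $|U\ra\la U|$ span a dense subspace of the compact operators on the symmetric $k$-particle space. Theorem \ref{thm:dF} now yields \eqref{moments}. The moments of $\mu_t$ are continuous in $t$, so the integrals in \eqref{H1} and \eqref{Liouville} are measurable in $t$.

\textbf{The bound \eqref{H1}.}
Choose an orthonormal basis $(f_n)$ of $L^2(\R^2)$ that consists of $C_c^\infty$ functions and whose span is dense in $H^1$. Let $P$ be the projection onto $f_1, \dots, f_{n_0}$, acting in $x_1$. We write
\[
P \nabla_1 \Psi = P D_1 \Psi - i \alpha P \sum_{l > 1} \nabla^\perp w_\eps(x_{1l}) \Psi - i \alpha \sum_{l > 1} P \, \nabla^\perp \omega(x_{1l}) \Psi
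\]
Expanding the square and using Lemma \ref{lem:Psi}, we bound the middle term by $C\Lambda + o(1)$, with $C$ independent of $P$ and $\eps$. By \eqref{W3}, the last term is at most $C_P \eps^{1/2} \Lambda$. We square, integrate in time, and let $N \to \infty$ and then $\eps \to 0$. By \eqref{moments},
\[
\int_0^T \int \sum_{n \leq n_0} |\la \nabla f_n, \vp \ra|^2 \, d\mu_t \, dt \leq C \sup_N \int_0^T \Lambda_N^2 \, dt
\]
with $C$ independent of $n_0$. As $n_0 \to \infty$ the sum increases to $\|\nabla \vp\|^2 \in [0, \infty]$, which proves \eqref{H1}.

\textbf{The limit of $\cM^\pm$.}
Again we treat the plus sign and drop the superscript. The quantity $\cM$ is a linear combination of three terms $\la Q_p \Psi, \cT \Psi \ra$, where $\cT$ acts on the first $m$ particles and
\[
(p, \cT, m) = (1, \, \partial_1 O, \, k), \qquad (1, \, K_{1,k+1} O, \, k+1), \qquad (k+1, \, [K_{k+1,1}, O], \, k+1)
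\]
Since $K$ is bounded and Lipschitz, $\cT$ is bounded on $H^\sigma(\R^{2m})$ for $0 \leq \sigma \leq 1$. We expand $Q_p$ and use \eqref{Hardy} and Lemma \ref{lem:Psi}. The terms $\partial w_R(x_{pl})$ with $l \leq m$ contribute $O_\eps(\alpha \Lambda^2)$. Those with $l > m$ are all equal by symmetry. In them we may replace $w_R$ by $w$ at the cost of $O_\eps(R^{1/2} \Lambda^2)$, because $|\partial w_R - \partial w| \leq R^{1/2} |x|^{-3/2}$. Thus
\begin{equation} \label{twoterms}
\la Q_p \Psi, \cT \Psi \ra = \la \Psi, \partial_p^* \cT \Psi \ra - \beta \la \Psi, \overline{\partial w(x_{p,m+1})} \, \cT \Psi \ra + o(1) \Lambda^2
\end{equation}

We claim that the two operators on the right, acting on $m$ and $m+1$ particles respectively, are compact from $H^{3/4}$ to $H^{-3/4}$. By \eqref{Hardy} they are bounded from $H^{1/2}$ to $H^{-1/2}$. By Rellich's theorem it therefore suffices to insert, on their right, a smooth cutoff to a large ball in each variable, with an error of small norm. Cutoffs in the marked variables have no effect, since $f$ has compact support. When $m = k+1$, a cutoff in $x_{k+1}$ changes $\cT$ by an operator of small norm on $H^{1/2}$, because $K$ and $\nabla K$ decay at infinity. For the same reasons we may insert a cutoff in $x_p$ on the left of $\cT$. Once $x_p$ is confined to a ball, a cutoff of $x_{m+1}$ to a much larger ball has a small effect, because $\partial w$ decays. This proves the claim.

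We may thus approximate both operators, in the norm of maps from $H^{3/4}$ to $H^{-3/4}$, by compact operators on $L^2$, to which \eqref{moments} applies. After integration in time, the errors are controlled by Lemma \ref{lem:Psi} and \eqref{control} before the limit, and by \eqref{H1} after it. The second operator in \eqref{twoterms} produces the mean field $\partial w * |\vp|^2$, which combines with $\partial_p$ to give $Q_\vp$. Evaluating the three terms on tensor powers of $\vp$, we obtain
\[
\int_{t_1}^{t_2} \cM \, dt \to \int_{t_1}^{t_2} \int |z|^{2k-2} \Big( z \big\la Q_\vp \vp, \partial f - \beta (\partial w_\eps * |\vp|^2) f \big\ra + z \la \vp, G_\eps f \ra - \bar{z} \la f, G_\eps \vp \ra \Big) \, d\mu_t \, dt
\]
where $G_\eps$ is the function $G^+$ of \eqref{hfactor} with $w_\eps$ in place of $w$.

Since $|\partial w_\eps| \leq |x|^{-1}$, \eqref{Hardy} and \eqref{meanfield} bound the integrand by $CM^2$ uniformly in $\eps$. We let $\eps \to 0$ by dominated convergence. Observe that
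\[
\Im \big( z \la \vp, G f \ra - \bar{z} \la f, G \vp \ra \big) = \Im \big( z \la \vp, (2\, \Re G) f \ra \big)
\]
Summing over the two signs and using \eqref{hfactor}, we see that $\sum_\pm c_\pm \Im \cM^\pm$ is replaced in the limit by $|z|^{2k-2} \Im (z \la h_\vp \vp, f \ra)$. So \eqref{approx} becomes \eqref{Liouville} for $f \in C_c^\infty$. The case $f \in H^1$ follows by density from \eqref{meanfield} and \eqref{H1}.
\end{proof}

\section{Closing the argument} \label{sec:closer}

It remains to show that the bound \eqref{H1}, whatever its size, prevents $\mu_t$ from leaving the solution of \eqref{CSS}.

\subsection{The difference estimate}

\begin{lem} \label{lem:diff}
Let $u, \vp \in H^1$ with $\|u\| = 1$ and $\|\vp\| \leq 1$. Put $z = \la u, \vp \ra$ and $\nu = 1 - |z|^2$. Then
\[
\big| \Im \big( \bar{z} \la u, (h_\vp - h_u) \vp \ra \big) \big| \leq C(\|u\|_{H^1}) \, M(\vp)^2 \, \nu \log \frac{e}{\nu}
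\]
\end{lem}
\begin{proof}
Multiplying $\vp$ by a phase, we may assume $z \geq 0$. Then $\delta := \vp - u$ satisfies $\|\delta\|^2 \leq 2(1 - z) \leq 2\nu$, and we may assume $\nu > 0$. Since $\la u, (h_\vp - h_u) u \ra$ is real, it is enough to bound $\la u, (h_\vp - h_u) \delta \ra$. Set
\[
\rho := |\vp|^2 - |u|^2, \qquad b := \beta \, \nabla^\perp w * (\bar{u} \delta), \qquad a := A_\vp - A_u = 2\, \Re b + \beta \, \nabla^\perp w * |\delta|^2
\]
The fields $a$ and $b$ are bounded and divergence free. Also
\[
\Im(\bar{\vp} \nabla \vp) - \Im(\bar{u} \nabla u) = \Im \big( \bar{\delta} \, \nabla(\vp + u) \big) + \nabla \Im(\bar{u} \delta)
\]
and the gradient integrates to zero against $b$. Moving the convolution in $h_\vp$ onto $\bar{u}\delta$, we obtain
\begin{equation} \label{expand}
\begin{split}
\la u, (h_\vp - h_u) \delta \ra
={}& \la -2i a \cdot \nabla u, \delta \ra + 2 \int b \cdot \Im \big( \bar{\delta} \, \nabla(\vp + u) \big) + 2\kappa \int \rho \, \bar{u} \delta \\
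& + 2 \int b \cdot \big( a |\vp|^2 + A_u \rho \big) + \int a \cdot (A_\vp + A_u) \, \bar{u} \delta
\end{split}
\end{equation}
Constants below depend on $\|u\|_{H^1}$.

\textbf{The quintic terms.}
By the Hardy--Littlewood--Sobolev inequality and \eqref{meanfield},
\[
\|b\|_{L^4} \lesssim \nu^{\frac12}, \qquad \|a\|_{L^4} \lesssim \|\rho\|_{L^{4/3}} \lesssim \nu^{\frac12} M^{\frac12}, \qquad \|A_\vp\|_{L^\infty} + \|\vp\|_{L^4}^2 \lesssim M
\]
H\"older's inequality then bounds the second line of \eqref{expand} by $C \nu M^{3/2}$.

\textbf{The local cubic term.}
Let $\lambda = \log(e/\nu)$ and $p = 8\lambda$, and suppose $\frac12 - \frac1p \leq \frac1r \leq \frac12$. We have $\|u\|_{L^p} \lesssim p^{1/2}$ and $\|\delta\|_{L^4}^2 \lesssim \nu^{1/2} M$. H\"older's inequality gives, for some $0 \leq \sigma \leq 1/\lambda$,
\begin{equation} \label{udelta}
\|u\delta\|_{L^r} \leq \|u\|_{L^p} \|\delta\|^{1-\sigma} \|\delta\|_{L^4}^{\sigma} \lesssim (\lambda \nu M)^{\frac12}
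\end{equation}
where we used $\nu^{-1/\lambda} \leq e$. Taking $r = 2$,
\[
\int |\rho \, u \delta| \lesssim \|u\delta\|^2 + \|u\delta\| \, \|\delta\|_{L^4}^2 \lesssim \lambda \nu M^{\frac32}
\]

\textbf{The magnetic terms.}
Take $\frac1r = \frac12 - \frac1p$. The norm of $|x|^{-1}$ in $L^{r'}$ of the unit disc is $O(p^{1/2})$. So \eqref{udelta} and \eqref{Hardy} give
\[
\|b\|_{L^\infty} \lesssim \|u\delta\|_{L^1} + p^{\frac12} \|u\delta\|_{L^r} \lesssim \lambda \nu^{\frac12} M^{\frac12},
\qquad
\|a\|_{L^\infty} \lesssim \|b\|_{L^\infty} + \|\delta\| \, \|\nabla \delta\| \lesssim \lambda \nu^{\frac12} M
\]
Hence the first two terms of \eqref{expand} are at most $C \lambda \nu M^{3/2}$.
\end{proof}

\subsection{The Gronwall argument}

\begin{prop} \label{prop:rigid}
Let $\mu_t$ be as in Proposition \ref{prop:limit}, and let $u \in C([0,\tau]; H^1)$ solve \eqref{CSS}, where $\tau \leq T$. Then $\mu_\tau$ is carried by $\{ e^{i\vartheta} u(\tau) : \vartheta \in \R \}$.
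\end{prop}
\begin{proof}
First let $f \in C^1([0,\tau]; H^1)$. We apply \eqref{Liouville} with $f$ frozen on each interval of a partition of $[0,\tau]$, sum, and let the mesh tend to zero. This extends \eqref{Liouville} to time-dependent $f$, with $\Re(\bar{z} \la \partial_t f, \vp \ra)$ added to $\Im(\bar{z} \la f, h_\vp \vp \ra)$.

By \eqref{meanfield}, $\partial_t u \in L^\infty_t H^{-1}$. Mollifying in time, we find such $f$ with $f \to u$ in $C_t H^1$ and $\partial_t f \to \partial_t u$ in $L^2_t H^{-1}$. In view of \eqref{H1} we may therefore take $f = u$. Then $z = \la u(t), \vp \ra$, and the added term is $-\Im(\bar{z} \la u, h_u \vp \ra)$. With $\nu = 1 - |z|^2 \in [0,1]$ we conclude that
\begin{equation} \label{Fnu}
\int F(\nu) \, d\mu_\tau - \int F(\nu) \, d\mu_0 = -2 \int_0^\tau \int F'(\nu) \, \Im \big( \bar{z} \la u, (h_\vp - h_u) \vp \ra \big) \, d\mu_t \, dt
\end{equation}
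for every polynomial $F$. By \eqref{H1} and the Weierstrass theorem, \eqref{Fnu} holds for every $F \in C^1([0,1])$.

For $\eta > 0$ choose
\[
F_\eta(\nu) := \int_0^\nu \frac{dr}{\eta + r \log(e/r)}
\]
The hypothesis on the data gives $\int |\la u_0, \vp \ra|^2 \, d\mu_0 = 1$, so $\nu = 0$ almost surely at time zero. Lemma \ref{lem:diff} and \eqref{Fnu} now yield
\[
\int F_\eta(\nu) \, d\mu_\tau \lesssim \int_0^T \int M^2 \, d\mu_t \, dt < \infty
\]
uniformly in $\eta$. As $\eta \to 0$, $F_\eta(\nu)$ increases to infinity for every $\nu > 0$. Hence $|\la u(\tau), \vp \ra| = 1$ for $\mu_\tau$-almost every $\vp$. Since $\|u(\tau)\| = 1$ and $\|\vp\| \leq 1$, this forces $\vp = e^{i\vartheta} u(\tau)$.
\end{proof}

\end{document}
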